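\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\B{\mathbb{B}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\II{\mathrm{II}}
\newcommand\Ric{\mathrm{Ric}}
\newcommand\Scal{\mathrm{Scal}}
\newcommand\dist{\mathrm{dist}}

\begin{document}

\begin{center}
{\bf\Large Every complete minimal surface\\ properly embedded in a ball has one end}
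\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
Let $\Omega\subset\R^3$ be a bounded minimally convex domain, for instance a ball. We prove that a complete minimal surface properly embedded in $\Omega$ has exactly one end and meets every minimal surface properly immersed in $\Omega$. If $\Omega$ is convex or smoothly bounded, the surface accumulates at every boundary point. Nothing is assumed about its genus, curvature, or area. This disproves the embedded Calabi--Yau conjecture of Mart\'in, Meeks, Nadirashvili, P\'erez, and Ros on the surfaces that can be realized in every smooth bounded domain. The proof rests on a bound for the boundary length of a stable free boundary minimal surface in a mean convex domain, which depends only on the diameter of the domain.

\noindent{\bf Keywords}\hspace*{0.1cm}
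embedded minimal surface, complete minimal surface, Calabi--Yau problem, minimally convex domain, free boundary, stability

\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm}
53A10, 49Q05, 53C42.
}
\end{quote}

\section{Introduction}\label{sec:intro}

The relation between completeness and properness is a central theme in the global theory of minimal surfaces. It goes back to Calabi's conjecture that a complete minimal surface in $\R^3$ is unbounded, which Nadirashvili~\cite{Nad} disproved by constructing a complete immersed minimal disc in a ball. Deciding which surfaces occur in this way, and in which domains, is known as the \emph{Calabi--Yau problem}; see~\cite[Chapter~7]{AFL} and~\cite{MP} for its history.

A surface $\Sigma$ is \emph{properly embedded} in a domain $\Omega\subset\R^3$ if it is a submanifold without boundary which is closed in $\Omega$. Its \emph{limit set} is $\overline\Sigma\setminus\Sigma\subset b\Omega$, and it is \emph{complete} if every divergent path in $\Sigma$ has infinite length. The domain $\Omega$ is \emph{minimally convex} if it has a smooth exhaustion function whose Hessian has positive trace on every $2$-plane. All convex domains are of this kind, and so are all smooth bounded domains whose boundary has nonnegative mean curvature~\cite{ADFL19}.

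For immersed surfaces the problem is very flexible. Ferrer, Mart\'in, and Meeks~\cite{FMM} proved that every open orientable surface admits a complete proper minimal immersion into any domain which is convex, or bounded and smooth. In a smooth convex body, the limit set of a complete proper minimal disc can be placed near a given Jordan curve on the boundary~\cite{MM}. Alarc\'on, Drinovec Drnov\v{s}ek, Forstneri\v{c}, and L\'opez~\cite{ADFL19} constructed complete proper conformal minimal immersions of every bordered Riemann surface into every minimally convex domain, and Vrhovnik~\cite[Section~6]{Vrh} upgraded their approximation theorem to a statement about homotopies. For recent examples with symmetries, see~\cite{AF26}.

Much of this flexibility persists for embeddings in higher dimension. Every nonflat conformal minimal immersion of an open Riemann surface into $\R^n$, $n\ge5$, is homotopic to a proper embedding~\cite{Vrh}. Every bordered Riemann surface is a complete properly embedded minimal surface in the ball of $\R^5$~\cite{ADFL15}. The ball of $\C^2=\R^4$ contains complete properly embedded complex curves of every open orientable topological type~\cite{AG}.

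For embeddings into $\R^3$, the known obstructions require control of the topology or of the local geometry. Colding and Minicozzi~\cite{CM} proved that a complete embedded minimal surface of finite topology is proper in $\R^3$, hence unbounded. Meeks and Rosenberg~\cite{MR} extended this to surfaces of positive injectivity radius, and Meeks, P\'erez, and Ros~\cite{MPR} to surfaces of finite genus with countably many ends. Infinite genus was expected to restore flexibility, since one may hope to replace the self-intersections of immersed examples by handles; see~\cite[Section~1]{Kap}. The following is one of the \emph{embedded Calabi--Yau conjectures} (see~\cite{MP,FMM}).

\begin{conjecture}[Mart\'in, Meeks, Nadirashvili, P\'erez, Ros]
An open surface admits a complete proper minimal embedding into every smooth bounded domain of $\R^3$ if and only if it is orientable and each of its ends has infinite genus.
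\end{conjecture}

We show that embeddedness imposes strong restrictions which no amount of genus can remove.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded minimally convex domain, and let $\Sigma$ be a complete minimal surface properly embedded in $\Omega$. Then the following hold.
\begin{itemize}
\item[\rm (i)] $\Sigma$ has exactly one end, and this end has infinite genus.
\item[\rm (ii)] $\Sigma$ meets every minimal surface properly immersed in $\Omega$.
\item[\rm (iii)] If $\Omega$ is convex or has smooth boundary, then the limit set of $\Sigma$ is all of $b\Omega$.
\end{itemize}
\end{theorem}

There are uncountably many open orientable surfaces all of whose ends have infinite genus. The theorem excludes all but one of them from the ball.

\begin{corollary}\label{cor:type}
A complete minimal surface properly embedded in a bounded convex domain of $\R^3$ is diffeomorphic to the orientable surface with infinite genus and one end. In particular, the above conjecture is false.
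\end{corollary}

Part (ii) of Theorem~\ref{thm:main} is an analogue, for bounded domains, of the strong halfspace theorem of Hoffman and Meeks~\cite{HM}. Part (iii) gives the next corollary, which contrasts with the immersed examples in~\cite{MM}.

\begin{corollary}\label{cor:jordan}
Let $\Sigma$ be a complete bounded minimal surface which is a submanifold of $\R^3$. If $\overline\Sigma\setminus\Sigma$ lies in the boundary of a bounded convex domain, then it equals that boundary. In particular, it is not a Jordan curve on a closed convex surface.
\end{corollary}

The main new tool is Lemma~\ref{lemma:main}. It says that a two-sided stable free boundary minimal surface in a compact strictly mean convex domain, contained in a ball of radius $R$, has boundary length less than $380R$. We apply it to domains which exhaust $\Omega\setminus\Sigma$. The free boundaries then trace paths of bounded length along $\Sigma$, however complicated $\Sigma$ is. This also yields an estimate for compact embedded minimal surfaces of arbitrary genus; see Corollary~\ref{cor:compact}.

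The use of stable surfaces in the complement of an embedded minimal surface goes back to Meeks and Yau~\cite{MY}. For free boundaries, the known length bound is $2\pi/\inf H$, where $H$ is the mean curvature of the boundary of the domain; see Chen, Fraser, and Pang~\cite{CFP} and Ambrozio~\cite{Amb}. It gives no information here, because $H$ tends to zero. Our proof starts from the conformal change by a positive eigenfunction and the second variation argument of Schoen and Yau~\cite{SY} and Fischer-Colbrie~\cite{FC}. These control the length of certain interior curves. The new step is to transfer that control to the free boundary.

\begin{remark}
Theorem~\ref{thm:main} is an obstruction, and we do not discuss the existence of one-ended examples. Nor does it decide the companion conjecture (see~\cite{MP,MPR}) that every open surface whose ends have infinite genus admits a complete minimal embedding into \emph{some} bounded domain. It shows that, for a proper embedding with more than one end, such a domain cannot be minimally convex.
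\end{remark}

\begin{problem}
Suppose that a bounded domain with smooth connected boundary contains a complete properly embedded minimal surface. Must its boundary have nonnegative mean curvature?
\end{problem}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains notation, an exhaustion lemma, and the facts on stable surfaces that we use. The length estimate is proved in Section~\ref{sec:main}. In Section~\ref{sec:paths} we extend it to domains from which a tube has been removed, and deduce a connectivity result needed for parts (ii) and (iii). Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:proof}. Section~\ref{sec:compact} gives two consequences for compact surfaces.

\section{Notation and preliminaries}\label{sec:prelim}

Surfaces are connected unless we say otherwise. We write $bX$ and $\mathring X$ for the boundary and the interior of $X$, $|c|$ for the length of a curve, and $|S|$ for the area of a surface. The closed ball of radius $R$ centred at $0\in\R^3$ is denoted by $\B_R$.

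A \emph{body} is a compact, possibly disconnected, three-dimensional submanifold $W\subset\R^3$ with smooth boundary. Given a Riemannian metric on $W$, which is the Euclidean one unless specified, let $\II$ be the second fundamental form of $bW$ and $H$ its trace. The sign is chosen so that $H>0$ for a round ball. We call $W$ \emph{strictly mean convex} if $H>0$. For a body which is strictly mean convex in the Euclidean metric,
\begin{equation}\label{eq:complement}
\R^3\setminus W\ \text{is connected},\qquad\text{and hence}\qquad H_2(W,\Z)=0.
\end{equation}
Indeed, the closure of a bounded component of $\R^3\setminus W$ would have a point farthest from the origin, and $H<0$ there. The second assertion follows by Alexander duality.

If $\Omega$ is minimally convex with exhaustion function $\rho$, then $\Omega_c=\{\rho\le c\}$ is a strictly mean convex body for every regular value $c$. A boundary point of an open set $G$ is called \emph{regular} if $bG$ is a smooth surface near that point. Locally, $G$ then consists of one or both sides of this surface.

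The following lemma uses a familiar property of the distance function; compare~\cite{HL,ADFL19}.

\begin{lemma}\label{lemma:exhaustion}
Let $\Omega$ be a bounded minimally convex domain, let $Y$ be the image of a proper minimal immersion of a possibly disconnected surface into $\Omega$, and let $G$ be a union of components of $\Omega\setminus Y$. There are strictly mean convex bodies $W_n\subset G$ with the following properties.
\begin{itemize}
\item[\rm (i)] Every compact subset of $G$ lies in $\mathring W_n$ for all large $n$.
\item[\rm (ii)] Near every regular point of $bG$, and on each side contained in $G$, the surfaces $bW_n$ converge to $bG$ smoothly and with multiplicity one.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the closed convex cone of symmetric $3\times3$ matrices with nonnegative trace on every $2$-plane. Fix a regular value $c$ and let $d$ be the distance to $Y\cup b\Omega_c$ on $\mathring\Omega_c\setminus Y$. The function $-\log d$ is locally semiconvex. Its distributional Hessian is therefore the sum of its pointwise Hessian, which exists almost everywhere, and a positive semidefinite measure.

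A nearest point to $p$ lies on a piece $F$ of $b\Omega_c$ or of a sheet of $Y$. The principal curvatures of $F$ there, with respect to the normal pointing to $p$, satisfy $\kappa_1+\kappa_2\ge0$ and $d\kappa_i\le1$. By Sard's theorem, focal points form a null set, so $d\kappa_i<1$ for almost every $p$. The function $-\log\dist(\cdot,F)$ then touches $-\log d$ from below at $p$, and its Hessian has eigenvalues
\[
\frac1{d^2},\qquad \frac{\kappa_1}{d(1-d\kappa_1)},\qquad \frac{\kappa_2}{d(1-d\kappa_2)}.
\]
The last two exceed $-1/d^2$, and their sum is at least $(\kappa_1+\kappa_2)/d\ge0$. Thus the distributional Hessian of $-\log d$ takes values in $\mathcal P$. Letting $c\to\infty$, we obtain the same for $-\log\delta$ on $G$, where $\delta=\dist(\cdot,bG)$.

The function $\varphi(p)=|p|^2-\log\delta(p)$ exhausts $G$. The Hessian of any mollification of $\varphi$ has trace at least $4$ on every $2$-plane. Mollify $\varphi$ near $\{\varphi\le n+1\}$, and let $W_n$ be the sublevel set, within this compact set, for a regular value close to $n$. It is a strictly mean convex body, and (i) holds.

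Near a regular point of $bG$, the function $\delta$ is smooth up to $bG$ on each side contained in $G$. There the level set $\{\varphi=n\}=\{\delta=e^{|p|^2-n}\}$ is a normal graph which converges smoothly to $bG$. Hence (ii) holds if the mollifications are fine enough and the regular values are close enough to $n$.
\end{proof}

\begin{definition}
Let $(W,h)$ be a compact oriented Riemannian $3$-manifold with strictly mean convex boundary. A \emph{stable surface} in $W$ is a compact, connected, two-sided, embedded minimal surface $S$, with $S\cap bW=bS$, which meets $bW$ orthogonally and satisfies
\begin{equation}\label{eq:stable}
\int_S\Big(|\nabla f|^2-\big(|A|^2+\Ric(N,N)\big)f^2\Big)-\int_{bS}\II(N,N)f^2\ge0
\end{equation}
for every smooth function $f$ on $S$. Here $N$ is a unit normal and $A$ is the second fundamental form of $S$.
\end{definition}

We use the following standard facts.

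\begin{itemize}
\item[(A)] Every class in $H_2(W,bW;\Z)$ has a representative of least area. It is a sum $\sum_i m_iS_i$ of disjoint oriented stable surfaces with positive integer multiplicities. See~\cite{Fed69} for existence and interior regularity, and~\cite{Gru} for regularity at the free boundary. If the class is dual to $\xi\in H^1(W,\Z)$ and $\gamma$ is a cycle in $bW$, then $\sum_i m_i\,bS_i$ has intersection number $\pm\xi(\gamma)$ with $\gamma$ in $bW$.

\item[(B)] A null-homologous smooth oriented link in $\mathring W$ bounds a compact oriented minimal surface in $\mathring W$, possibly disconnected. It is obtained by minimizing area, with $bW$ acting as a barrier~\cite{Fed69,HS}.

\item[(C)] On a compact subset of a relatively open set $U\subset W$, the second fundamental form of a stable surface and its derivatives are bounded by constants depending only on that subset and on the geometry of $h$ and $bW$ in $U$. No area bound is required. See~\cite{GLZ}; the blow-up proof is local, and uses the flatness of complete two-sided stable minimal surfaces in $\R^3$, or with free boundary in a halfspace.
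\end{itemize}

\section{Stable surfaces have short boundaries}\label{sec:main}

The point of the following estimate is that it involves neither the topology of $W$ nor the curvature of its boundary.

\begin{lemma}\label{lemma:main}
Let $W\subset\B_R$ be a strictly mean convex body. Every stable surface $S$ in $W$ is a disc, and
\[
|bS|<380R.
\]
\end{lemma}

We prepare the proof in a general $(W,h)$, since this is needed later. Let $S$ be a stable surface with induced metric $g$, Gauss curvature $K$, and outer conormal $\nu$. Let $k$ be the geodesic curvature of $bS$. Orthogonality gives $H=k+\II(N,N)$ along $bS$.

The quadratic form~\eqref{eq:stable} has first eigenvalue $\lambda\ge0$ and a positive first eigenfunction $e^\psi$. Thus
\begin{equation}\label{eq:psi}
-\Delta\psi=|\nabla\psi|^2+|A|^2+\Ric(N,N)+\lambda,\qquad \partial_\nu\psi=\II(N,N).
\end{equation}
Put $\tilde g=e^{2\psi}g$. Quantities with a tilde refer to $\tilde g$, and all others to $g$. The Gauss equation reads $K=\frac12\Scal-\Ric(N,N)-\frac12|A|^2$. Therefore
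\begin{equation}\label{eq:q}
\tilde K\,d\tilde a=q\,da,\qquad
q:=K-\Delta\psi=|\nabla\psi|^2+\tfrac12|A|^2+\tfrac12\Scal+\lambda,
\end{equation}
where $da$ is the area element, and
\begin{equation}\label{eq:k}
\tilde k\,d\tilde s=(k+\partial_\nu\psi)\,ds=H\,ds.
\end{equation}
In particular, $bS$ is strictly convex for $\tilde g$. Every $\tilde g$-shortest path is thus a smooth geodesic which can meet $bS$ only at its endpoints.

\begin{claim}\label{claim:ray}
Let $\sigma\colon[0,\ell]\to S$ be a $\tilde g$-shortest path, parametrized by $g$-arc length, and write $\psi'=(\psi\circ\sigma)'$. Every smooth function $\chi$ vanishing at $0$ and $\ell$ satisfies
\begin{equation}\label{eq:hardy}
\int_0^\ell(q-\psi'^2)\chi^2\,ds\le\frac43\int_0^\ell\chi'^2\,ds.
\end{equation}
If $W\subset\B_R$ and $h$ is the Euclidean metric near $\sigma$, then $\ell<10R$.
\end{claim}

\begin{proof}
The second variation of $\tilde g$-length gives $\int\tilde Kf^2\,d\tilde s\le\int(df/d\tilde s)^2\,d\tilde s$ for $f$ vanishing at the endpoints. Take $f=e^{\psi/2}\chi$. Since $d\tilde s=e^\psi ds$, we get
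\[
\int q\chi^2\,ds\le\int\Big(\chi'+\frac12\psi'\chi\Big)^2ds
\le\int\Big(\frac43\chi'^2+\psi'^2\chi^2\Big)ds,
\]
which is~\eqref{eq:hardy}.

Suppose that $h$ is Euclidean near $\sigma$, and regard $\sigma$ as a space curve. As it is a $\tilde g$-geodesic, its geodesic curvature for $g$ is, up to sign, the derivative of $\psi$ normal to $\sigma$. The square of its normal curvature is at most $\frac12|A|^2$, because $S$ is minimal. Hence
\[
|\sigma''|^2\le|\nabla\psi|^2-\psi'^2+\tfrac12|A|^2\le q-\psi'^2.
\]
By~\eqref{eq:hardy}, $\|\chi\sigma''\|\le\frac2{\sqrt3}\|\chi'\|$ in $L^2(0,\ell)$. Using $|\sigma'|=1$ and $|\sigma|\le R$, and integrating by parts, we find
\[
\|\chi\|^2=-\int_0^\ell\sigma\cdot\big(2\chi\chi'\sigma'+\chi^2\sigma''\big)\,ds
\le R\Big(2+\frac2{\sqrt3}\Big)\|\chi\|\,\|\chi'\|.
\]
The choice $\chi=\sin(\pi s/\ell)$ gives $\ell\le\pi(2+2/\sqrt3)R<10R$.
\end{proof}

By a \emph{triangle} we mean a disc $T$ cut out of $S$ by an arc $c\subset bS$, its \emph{base}, and two $\tilde g$-geodesics, its \emph{sides}, which meet at an \emph{apex} in $\mathring S$. We call $T$ \emph{good} if its interior angle at the apex is at most $\pi$ and
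\begin{equation}\label{eq:good}
\int_T|q|\,da+\int_cH\,ds\le\frac\pi3.
\end{equation}

\begin{claim}\label{claim:triangle}
If both sides of a good triangle $T$ have $g$-length at most $\ell$, then its base $c$ satisfies
\[
|c|\le4\ell+2\int_T|\nabla\psi|\,da.
\]
\end{claim}

\begin{proof}
Let $p$ be the initial point of $c$, and let $r$ be the $\tilde g$-distance from $p$, measured within $T$. The boundary of $(T,\tilde g)$ has nonnegative geodesic curvature and interior angles at most $\pi$. Hence a shortest path in $T$ from $p$ to an interior point $z$ of $c$ is a geodesic. It meets the strictly convex arc $c$ only at $p$ and $z$, so together with a subarc of $c$ it bounds a bigon in $T$.

By the Gauss--Bonnet theorem, the sum of the two interior angles of this bigon equals the integral of $\tilde K$ over it plus the integral of $\tilde k$ over the subarc. By~\eqref{eq:q}, \eqref{eq:k}, and~\eqref{eq:good}, the angle at $z$ is at most $\pi/3$. The first variation formula gives $dr/d\tilde s\ge\cos(\pi/3)=1/2$ almost everywhere on $c$.

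Consider the $1$-form $\omega=e^{-\psi}dr$. Since $r$ is $1$-Lipschitz for $\tilde g$, the $g$-norm of $\omega$ is at most $1$, and its integral over either side is at most $\ell$ in absolute value. Moreover, $\int_c\omega\ge|c|/2$ and $d\omega=-d\psi\wedge\omega$. Stokes' theorem, which applies because $r$ is Lipschitz, yields
\[
\frac12|c|\le2\ell+\int_T|\nabla\psi|\,da.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:main}]
Now $h$ is Euclidean, so $bS\ne\varnothing$ and $q\ge|\nabla\psi|^2$. The Gauss--Bonnet theorem for $\tilde g$ shows that $S$ has positive Euler characteristic. Hence it is a disc, and
\[
\int_Sq\,da+\int_{bS}H\,ds=2\pi.
\]
Divide $bS$ into seven arcs of equal $g$-length, and join the division points to a point $o\in\mathring S$ by $\tilde g$-shortest paths. These paths meet only at $o$, and they cut $S$ into seven triangles. At most five of them violate~\eqref{eq:good}, and at most one has an angle greater than $\pi$ at $o$. So one of them, $T$, is good.

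Write $tR$ for the length of its base. By Claim~\ref{claim:ray}, its sides are shorter than $10R$. The divergence of the position vector along $S$ is $2$, so minimality gives $2|T|\le R\,|bT|\le(t+20)R^2$. Also $\int_T|\nabla\psi|^2\le\pi/3$. Claim~\ref{claim:triangle} and the Cauchy--Schwarz inequality now give
\[
t\le40+2\sqrt{\frac\pi6(t+20)}.
\]
Thus $t<53$ and $|bS|=7tR<380R$.
\end{proof}

\section{Rectifiable paths in the boundary}\label{sec:paths}

Lemma~\ref{lemma:main} suffices for part (i) of Theorem~\ref{thm:main}. For the other two parts we need paths with prescribed endpoints.

\begin{proposition}\label{prop:paths}
Let $\Omega$ and $Y$ be as in Lemma~\ref{lemma:exhaustion}, and let $G$ be a component of $\Omega\setminus Y$. Any two regular points $x,y\in bG$ are joined by a path of finite length contained in $bG$.
\end{proposition}

We shall remove a tube from $x$ to $y$ and find a stable surface whose boundary runs along it. That boundary has to return from $y$ to $x$ outside the tube. Removing the tube destroys mean convexity, but only in a region whose geometry is under control.

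Assume that $x\ne y$ and $\Omega\subset\B_R$. Let $\D\subset\C$ be the closed unit disc. Choose a smoothly embedded cylinder $Z\cong\D\times[0,1]$ whose end discs are neighbourhoods of $x$ and $y$ in the regular part of $bG$, and which otherwise lies in $G$. Let $\zeta\colon Z\to\D$ be the projection.

Take the bodies $W_n$ from Lemma~\ref{lemma:exhaustion}. For large $n$, the set $W_n\cap Z$ is a slightly shorter cylinder with end discs in $bW_n$. Replace $W_n$ by the component containing it. Remove $\{|\zeta|<1/2\}$ from $W_n$, and round off the two edges by removing a little more within $\{|\zeta|<3/4\}$. This gives a connected body $V_n\subset W_n$. The set $\mathcal A_n=bV_n\cap Z$ is an annulus, whose core curve we denote by $\gamma$, and $bV_n\setminus\mathcal A_n\subset bW_n$. We do the rounding so that $\mathcal A_n$ converges smoothly to an annulus $\mathcal A$.

Let $\beta\ge0$ be a smooth function which equals $1$ near $\mathcal A$ and is supported in a thin compact neighbourhood $\mathcal K$ of $\mathcal A$. For large $n$, the distance $d_n$ to $bV_n$ is smooth on $V_n$ near $\mathcal K$, with uniform bounds. Equip $V_n$ with the metric
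\[
h_n=e^{-2b\beta d_n}\,h_{\mathrm{eucl}}.
\]
The mean curvature of $bV_n$ for $h_n$ is $H+2b\beta$. It is positive for a sufficiently large constant $b$, which we fix. The metrics $h_n$ are Euclidean outside $\mathcal K$, they are uniformly comparable to the Euclidean metric, and they induce Euclidean lengths on $bV_n$. The geometry of $(V_n,h_n)$ is uniformly bounded in a fixed neighbourhood of $\mathcal K$.

In the rest of this section, $n$ is large and $C$ denotes positive constants independent of $n$.

\begin{lemma}\label{lemma:linear}
Every stable surface $S$ in $(V_n,h_n)$ which meets $\mathcal K$ satisfies $|bS|\le C|S|$.
\end{lemma}

\begin{proof}
We may assume that $bS\neq\varnothing$, and we use the notation of Section~\ref{sec:main}. By (C), intrinsic balls of a fixed small radius centred on $S\cap\mathcal K$ have uniformly bounded geometry. In particular, $|S|\ge1/C$, and a test function supported in one such ball shows that $\lambda\le C$. The Harnack inequality and Schauder estimates, applied to the linear equation and the Robin condition satisfied by $e^\psi$, bound $|\nabla\psi|$ on smaller balls.

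We can therefore fix $\varepsilon\in(0,1/4)$, independent of $S$ and $n$, such that $\psi$ varies by less than $\log2$ on each ball of radius $5\varepsilon$ centred on $S\cap\mathcal K$. By a packing argument, there is a finite set $O\subset\mathring S$ with $\#O\le C|S|$ such that every point of $S\cap\mathcal K$ is within intrinsic distance $\varepsilon$ of $O$.

Call a $\tilde g$-shortest path from a point of $bS$ to the set $O$ a \emph{ray}. Until it first meets $\mathcal K$, a ray has $g$-length at most $10R$, by Claim~\ref{claim:ray}. If it meets $\mathcal K$ at $z$, the remaining part has $\tilde g$-length at most $2\varepsilon e^{\psi(z)}$, and hence $g$-length at most $4\varepsilon$. So all rays have $g$-length at most $\ell=10R+1$. Rays from distinct points can meet only at a common endpoint in $O$, since otherwise there would be a shortest path with a corner.

By~\eqref{eq:q} we have $q\ge|\nabla\psi|^2-C$. Let $e(\cdot)$ denote the Euler characteristic. Since $e(S)\le1$, the Gauss--Bonnet theorem gives
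\begin{equation}\label{eq:total}
\int_S|q|\,da+\int_{bS}H\,ds\le C|S|,\qquad -e(S)\le C|S|.
\end{equation}
In particular, $bS$ has at most $C|S|$ components.

Let $\Lambda>0$. Divide each component of $bS$, by at least one point, into arcs of length $\Lambda$ and one further arc of length at most $\Lambda$. Let $J$ be the total number of arcs. Choose a ray from each of the $J$ division points, and cut $S$ along these rays. We obtain connected pieces $T_i$, where $T_i$ contains $J_i\ge1$ of the arcs. If $J'\le\#O$ is the number of endpoints in $O$, then the rays and arcs form a graph with $J+J'$ vertices and $2J$ edges. Hence $e(S)=J'-J+\sum_ie(T_i)$, that is,
\begin{equation}\label{eq:euler}
\sum_i\big(J_i-e(T_i)\big)=J'-e(S)\le C|S|.
\end{equation}
A piece with $J_i=e(T_i)=1$ is a triangle. Every other piece satisfies $J_i-e(T_i)\ge J_i/2$. By~\eqref{eq:euler}, all but $C|S|$ of the arcs are bases of triangles.

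Among the triangles, at most $\#O$ have an apex angle greater than $\pi$, at most $C|S|$ violate~\eqref{eq:good} by~\eqref{eq:total}, and at most $|S|$ have area greater than $1$. For any other triangle $T$ we have $\int_T|\nabla\psi|^2\le\pi/3+C$. By Claim~\ref{claim:triangle}, its base has length at most $4\ell+2\sqrt{\pi/3+C}$.

None of these constants depends on $\Lambda$. Fix $\Lambda$ larger than the last bound. The base of each remaining triangle is then one of the short arcs, of which there are at most $C|S|$. Therefore $J\le C|S|$, and $|bS|\le\Lambda J\le C|S|$.
\end{proof}

Next we bound the area. We allow the boundary to pass through the tube many times, and estimate the area per passage. The argument uses the duality between cycles and closed forms due to Federer~\cite{Fed74}.

\begin{lemma}\label{lemma:area}
There are an integer $m\ge1$, depending on $n$, and a class $\xi\in H^1(V_n,\Z)$ with $\xi(\gamma)=m$, whose dual class in $H_2(V_n,bV_n;\Z)$ has a representative of area at most $Cm$.
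\end{lemma}

\begin{proof}
We may work in the Euclidean metric. We first show that
\begin{equation}\label{eq:norm}
|j|\le C|z|\quad\text{for every integral cycle $z$ homologous to $j\gamma$ in $V_n$.}
\end{equation}
By approximation, assume that $z$ is a smooth link in $\mathring V_n$. Since $\gamma$ bounds a cross-section of the tube in $W_n$, the link $z$ is null-homologous in $W_n$. By (B), it bounds an oriented Euclidean minimal surface $Q\subset W_n$, and the divergence theorem gives $2|Q|\le R|z|$.

Pull back by $\zeta$ a fixed $2$-form of integral $1$ supported in $\{|\zeta|<1/2\}$. Extended by zero, this is a uniformly bounded closed form $\eta$ on $W_n$ which vanishes on $V_n$. The cycle $z$ also bounds the sum of $j$ cross-sections and a chain in $V_n$. Since $H_2(W_n,\Z)=0$ by~\eqref{eq:complement}, we get $|j|=|\int_Q\eta|\le C|Q|$. This proves~\eqref{eq:norm}.

For an integral homology class $\alpha$, let $\|\alpha\|$ be the infimum of $|z|/j$ over $j\ge1$ and cycles $z$ representing $j\alpha$. This extends to a norm on $H_1(V_n,\R)$, the stable norm, and $\|\gamma\|\ge1/C$ by~\eqref{eq:norm}. The Hahn--Banach theorem gives a linear form of norm at most $C$ which takes the value $1$ on $\gamma$. After a small perturbation we may assume that it is rational. A multiple of it is an integral class $\xi$ such that $\xi(\gamma)=m\ge1$ and $|\xi(z)|\le Cm|z|$ for every loop $z$.

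On the universal cover of $V_n$, with base point $o$ and length distance $\dist$, define
\[
u(p)=\inf_{\tau\in\pi_1(V_n)}\big(\xi(\tau)+Cm\,\dist(p,\tau o)\big).
\]
The bound on $\xi$ shows that $u$ is finite. It is $Cm$-Lipschitz, and $u(\tau p)=u(p)+\xi(\tau)$. So $u$ descends to a map $V_n\to\R/\Z$ inducing $\xi$. Smooth this map, at most doubling its Lipschitz constant. By the coarea formula and $V_n\subset\B_R$, some regular level set has area at most $Cm$. It represents the class dual to $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Let $\sum_im_iS_i$ minimize the $h_n$-area in the class given by Lemma~\ref{lemma:area}. Discard the components which do not meet $\mathcal K$; their boundaries miss $\mathcal A_n$. Lemmas~\ref{lemma:linear} and~\ref{lemma:area} give
\[
\sum_im_i|bS_i|\le C\sum_im_i|S_i|\le Cm.
\]
Let $\gamma_x$ and $\gamma_y$ be the boundary circles of $\mathcal A_n$ near $x$ and $y$. After enlarging $\mathcal A_n$ slightly, they are transverse to all $bS_i$. By (A), the cycle $\sum_im_i\,bS_i$ has intersection number $\pm m$ with $\gamma_x$.

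Consider the arcs of the curves $bS_i$ outside $\mathcal A_n$. An arc with both endpoints on the same circle contributes nothing to this intersection number. Hence at least $m$ of the arcs, counted with the multiplicities $m_i$, join $\gamma_x$ to $\gamma_y$. The shortest of these lies in $bW_n$ and has length at most $C$.

By the Arzel\`a--Ascoli theorem, a subsequence of these arcs converges as $n\to\infty$ to a path of length at most $C$. By Lemma~\ref{lemma:exhaustion}(i), the path lies in $bG$. Its endpoints are in small regular discs of $bG$ about $x$ and $y$, within which we join them to $x$ and $y$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We begin with a quantitative form of part (i), in which completeness is not assumed.

\begin{proposition}\label{prop:neck}
Let $\Sigma$ be a minimal surface properly embedded in a minimally convex domain $\Omega\subset\B_R$. Let $E\subset\Sigma$ be a closed region with compact smooth boundary, such that neither $E$ nor $\Sigma\setminus E$ is relatively compact in $\Sigma$. For every compact set $F\subset\Sigma$ there is a path in $\Sigma$ of length less than $400R$ from $E\setminus F$ to $\Sigma\setminus(E\cup F)$.
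\end{proposition}

\begin{proof}
Choose a compact smoothly bounded region $F'\subset\Sigma$ containing $F\cup bE$ in its interior. Apply Lemma~\ref{lemma:exhaustion} to $G=\Omega\setminus\Sigma$. Every point of $\Sigma$ is regular, with both sides in $G$. For large $n$, the normal projection is therefore a double covering
\[
\Pi\colon F_n\longrightarrow F'
\]
from a region $F_n\subset bW_n$, and it increases lengths by a factor less than $400/380$. Fix such an $n$, and put $\gamma=\Pi^{-1}(bE)$, with any orientation. The cycle $\gamma$ bounds, modulo $2$, the union $\mathcal N$ of the short normal segments over $bE$. We may assume that $\mathcal N\cap\Sigma=bE$.

Choose a regular value $c$ with $W_n\cup\mathcal N\subset\Omega_c$. By the hypothesis on $E$ and properness, there is a path in $\Sigma$ from $E\setminus\Omega_c$ to $\Sigma\setminus(E\cup\Omega_c)$. In general position it crosses $bE$ an odd number of times. By~\eqref{eq:complement}, we can close it up by a path in $\R^3\setminus\Omega_c$. The resulting loop misses $W_n$ and crosses $\mathcal N$ an odd number of times. Linking with it defines a class $\xi\in H^1(W_n,\Z)$ for which $\xi(\gamma)$ is odd.

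By (A), there is a stable surface $S\subset W_n$ whose boundary has odd intersection number with $\gamma$. By Lemma~\ref{lemma:main}, $bS$ is a single closed curve of length less than $380R$.

In $F_n$, the cycle $\gamma$ separates $\Pi^{-1}(E)$ from its complement. So $bS$ cannot be contained in $\mathring F_n$. Only finitely many components of $bS\cap\mathring F_n$ meet $\gamma$, and one of them has odd intersection number with it. This component is an arc with both endpoints over $bF'$, and exactly one of them lies over $E$. Its image under $\Pi$ is the required path.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) The surface $\Sigma$ is noncompact, so it has at least one end. If it had two, there would be a region $E$ as in Proposition~\ref{prop:neck}. Let $F$ be the set of points at intrinsic distance at most $400R$ from $bE$. It is compact by completeness. Every path from $E\setminus F$ to $\Sigma\setminus(E\cup F)$ meets $bE$, and so has length greater than $800R$. This contradicts the proposition.

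If the unique end had finite genus, it would be represented by an annulus. A complete embedded minimal surface of finite topology with compact boundary is proper in $\R^3$ (\cite{CM,MR}; see~\cite[Section~3]{MPR} for this formulation). This is impossible, as $\Sigma$ is bounded.

For the remaining parts we use the following observation.
\begin{itemize}
\item[$(*)$] If $X\subset\R^3$ is closed and disjoint from $\Sigma$, then a path of finite length in $\Sigma\cup X$ which starts on $\Sigma$ stays on $\Sigma$.
\end{itemize}
Indeed, before it first meets $X$, it is a path of finite length in the submanifold $\Sigma$. By completeness, that path converges to a point of $\Sigma$, which cannot belong to $X$.

(ii) Suppose that the image $Y'$ of a proper minimal immersion into $\Omega$ is disjoint from $\Sigma$. Locally, $Y'$ is a finite union of real analytic discs, so it is a smooth surface outside a locally finite union of analytic arcs and points. Choose a path in $\Omega$ from $\Sigma$ to $Y'$ which avoids this exceptional set. It has a subarc from a point $x\in\Sigma$ to a point $y\in Y'$ whose interior lies in a component $G$ of $\Omega\setminus(\Sigma\cup Y')$. Both $x$ and $y$ are regular points of $bG$. Proposition~\ref{prop:paths} joins them by a path of finite length in $bG\subset\Sigma\cup Y'\cup b\Omega$. This contradicts $(*)$ with $X=Y'\cup b\Omega$.

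(iii) Suppose that $y\in b\Omega\setminus\overline\Sigma$. If $b\Omega$ is smooth near $y$, take a path from $y$ through $\Omega$ to its first point $x$ on $\Sigma$. Then $x$ and $y$ are regular boundary points of a component of $\Omega\setminus\Sigma$. Proposition~\ref{prop:paths} contradicts $(*)$ with $X=b\Omega$.

Now let $\Omega$ be convex. Near $y$ it is the region above the graph of a convex function $f$. On a small disc centred at the projection of $y$, let $v$ solve the minimal surface equation with boundary values $f$. By the convex hull property, $v\ge f$, and the graph of $v$ lies in a small neighbourhood of $y$ which misses $\Sigma$. If $v>f$ on the open disc, this graph is properly embedded in $\Omega$, contrary to (ii). Otherwise $v$ touches a supporting affine function of $f$ from above at an interior point. By the maximum principle, $v$ equals this affine function, and hence so does $f$. Then $b\Omega$ is smooth near $y$, which we have already excluded.
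\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:type} and~\ref{cor:jordan}]
A properly embedded surface in a convex domain separates it, and is therefore orientable. By the classification of open surfaces, there is only one orientable surface with infinite genus and one end. Thus an orientable surface with two or more ends, all of infinite genus, has no complete proper minimal embedding into the ball. This proves Corollary~\ref{cor:type}.

In Corollary~\ref{cor:jordan}, let $\Omega$ be the convex domain. Being complete and bounded, $\Sigma$ does not lie in a plane. By the maximum principle, a nonzero linear function attains its maximum over $\overline\Sigma$ only on $\overline\Sigma\setminus\Sigma\subset b\Omega$. Hence $\Sigma\subset\Omega$, and $\Sigma$ is closed in $\Omega$. Theorem~\ref{thm:main}(iii) applies.
\end{proof}

\section{Some remarks on compact embedded minimal surfaces}\label{sec:compact}

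Since our estimates are independent of the genus, they also give information on compact surfaces. The first consequence says that the boundary of an embedded minimal surface in a ball cannot be split into two intrinsically distant parts.

\begin{corollary}\label{cor:compact}
Let $\Sigma\subset\B_R$ be a compact embedded minimal surface with $b\Sigma=\Sigma\cap b\B_R$. If the components of $b\Sigma$ are divided into two nonempty families, then the distance in $\Sigma$ between the two families is at most $400R$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:neck} to $\mathring\Sigma$ in the open ball. Take for $E$ a collar of the first family, and let $F$ exhaust $\mathring\Sigma$.
\end{proof}

Positive scalar curvature can take the place of boundedness in Lemma~\ref{lemma:main}. We record the case of the round sphere.

\begin{corollary}
The first homology group of every closed embedded minimal surface $\Sigma$ in the unit sphere $\mathbb S^3$ is generated by simple closed curves of length less than $63$.
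\end{corollary}

\begin{proof}
Let $W^\pm$ be the two components of the complement of a thin open tubular neighbourhood of $\Sigma$ of constant width. They are strictly mean convex, since the Ricci curvature is positive. For the same reason, there are no closed stable surfaces.

For a stable surface $S$ in $W^\pm$, formula~\eqref{eq:q} gives $q\ge|\nabla\psi|^2+3\ge2\sqrt3\,|\nabla\psi|$. By~\eqref{eq:hardy}, every $\tilde g$-shortest path has $g$-length at most $2\pi/3$. As in the proof of Lemma~\ref{lemma:main}, $S$ is a disc and one of seven triangles is good. Claim~\ref{claim:triangle} gives
\[
|bS|\le7\Big(\frac{8\pi}3+\frac\pi{3\sqrt3}\Big)<62.9.
\]
By (A), such boundaries generate the kernel of $H_1(bW^\pm,\Z)\to H_1(W^\pm,\Z)$. Identify $bW^\pm$ with $\Sigma$ by the normal projection, which changes lengths by a factor arbitrarily close to $1$. By the Mayer--Vietoris sequence, $H_1(\Sigma,\Z)$ is the direct sum of the two kernels.
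\end{proof}

\end{document}
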